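\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{setup}[theorem]{Set-up}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
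\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\codim}{codim}

\title{Alpha invariants and Betti numbers of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the singularities of anticanonical divisors in terms of cohomology. Let $X$ be a rationally connected projective manifold with $-K_X$ nef, and let $r(X)$ be the dimension of the part of its cohomology spanned by algebraic cycles. We show that
$$
\lct(X,D)\geq \frac{1}{r(X)}
$$
for every effective $\QQ$-divisor $D\equiv -K_X$. In particular, every Fano manifold satisfies $\alpha(X)\geq 1/r(X)$, and equality characterizes projective space. No stability is assumed. The proof turns a very singular divisor into Pad\'e approximants for the quantum differential equation.

The method also gives sharp bounds for anticanonical linear systems whose base loci have higher codimension, and for the successive minima of a divisorial valuation. As a consequence, $(-K_X)^n\leq (n\,r(X))^n$ in dimension $n$.
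\end{abstract}

\maketitle

\section{Introduction}

Tian's alpha invariant \cite{Tia87} of an $n$-dimensional Fano manifold $X$ is
$$
\alpha(X)=\inf\{\lct(X,D)\mid 0\leq D\sim_{\QQ}-K_X\}.
$$
Bounding it from below is a basic problem in the theory of Fano varieties, since such a bound controls the anticanonical degree. Birkar \cite{Bir21} proved that a positive lower bound exists in each dimension, even for varieties with $\epsilon$-log canonical singularities, but his bound is not explicit. Sharp bounds are known under additional hypotheses. Ambro \cite{Amb16} treated toric varieties. For K-semistable $X$, Fujita and Odaka \cite{FO18} proved that $\alpha(X)\geq 1/(n+1)$, Jiang \cite{Jia17} showed that equality forces $X\simeq\PP^n$, and Zhu \cite{Zhu18} extended the inequality to higher codimension.

Without K-semistability, the inequality $\alpha(X)\geq 1/(n+1)$ is false. Debarre's Fano manifolds of large degree \cite[\S 5.11]{Deb01} show that no polynomial in $n$ can take the place of $n+1$. This paper solves the problem of finding a sharp lower bound valid for all Fano manifolds, together with its equality case. The number $n+1$ has to be read as the rank of the cohomology of $\PP^n$.

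For a smooth complex projective variety $X$, let $h_j$ be the dimension of the subspace of $H^{2j}(X,\CC)$ spanned by algebraic cycles, and put $r(X)=h_0+\dots+h_n$. Then
$$
n+1\leq r(X)\leq\sum_j h^{j,j}(X)\leq\sum_j b_{2j}(X).
$$

\begin{theorem}[also Theorems \ref{thm:codim} and \ref{thm:equality}]\label{thm:intro1}
Let $X$ be a smooth rationally connected projective variety with $-K_X$ nef. Then every effective $\QQ$-divisor $D\equiv-K_X$ satisfies
$$
\lct(X,D)\geq\frac{1}{r(X)}.
$$
If $X$ is Fano, then $\alpha(X)\geq 1/r(X)$, with equality if and only if $X\simeq\PP^n$.
\end{theorem}

The estimate improves when the base locus is smaller.

\begin{theorem}[also Theorem \ref{thm:codim}]\label{thm:intro2}
Let $X$ be a smooth rationally connected projective variety with $-K_X$ nef. Let $\fb$ be the base ideal of a linear system of divisors numerically equivalent to $-NK_X$, whose base locus has codimension at least $k$, where $1\leq k\leq n$. Then
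$$
N\cdot\lct(X,\fb)\geq\frac{k}{k+h_k+h_{k+1}+\dots+h_n}.
$$
\end{theorem}

Different codimensions can also be combined. For a prime divisor $E$ over a Fano manifold $X$, let $\tau_k(E)$ be the supremum of $\ord_E(\fb)/N$ over all $N$ and all $\fb$ as in Theorem \ref{thm:intro2}. Let $A_X(E)$ be the log discrepancy of $E$.

\begin{theorem}[also Theorem \ref{thm:minima}]\label{thm:intro3}
For every prime divisor $E$ over a Fano manifold $X$,
$$
\tau_1(E)+\dots+\tau_n(E)\leq r(X)\,A_X(E).
$$
\end{theorem}

Linear subspaces of $\PP^n$ give equality in Theorems \ref{thm:intro2} and \ref{thm:intro3}. Example \ref{ex:sharp} gives weak Fano manifolds of every dimension $n\geq2$, other than $\PP^n$, with equality in the first inequality of Theorem \ref{thm:intro1}. It also shows that nefness is necessary. When $r(X)=n+1$, we obtain the inequalities of Fujita--Odaka and Zhu, and Jiang's characterization, with no stability hypothesis. In general, $\sqrt[n]{(-K_X)^n}\leq n\,r(X)$ by Corollary \ref{cor:degree}. These results do not give a new bound in terms of the dimension alone.

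The proof compares two estimates for the quantum differential equation of $X$, which is a linear system of rank $r(X)$ with polynomial coefficients. Put $\lambda=\lct(X,\fb)$. Contact of order $\ell$ with $\fb$ imposes only $\lambda\ell$ conditions on a rational curve through a general point, but it forces the anticanonical degree to be at least $\ell/N$. Counting such curves gives a linear combination of the components of a solution, with polynomial coefficients of degree at most $\lambda\ell$, which vanishes to order at least $\ell/N$. A Wronskian argument shows that a nonzero combination of this kind vanishes to order at most $r(X)\lambda\ell+O(1)$. The main task is to prove that our combination is nonzero. This follows from a dimension count which removes all reducible curves.

Several ingredients are borrowed. The balance between discrepancies and contact orders in Lemma \ref{lem:dimension} is the one used by He, Sheshmani and Yau \cite[\S 3]{HSY26} for virtual dimensions on resolutions of threefolds. We combine it with Musta\c{t}\u{a}'s description of thresholds by jets \cite{Mus02}. The polynomial in Proposition \ref{prop:polynomial} is a variant of the Seidel element \cite{Sei97}, and the localization argument is the one used for shift operators in \cite{Iri17}. The description of point descendants as equivariant volumes of spaces of based maps goes back to Givental \cite{Giv96} and Braverman \cite{Bra04}. Free curves were used by Koll\'ar and Ruan to produce nonzero Gromov--Witten invariants, and recently by Wu \cite{Wu26} to prove positivity of point descendants. Finally, Lemma \ref{lem:wronskian} is an elementary form of Shidlovsky's multiplicity estimate \cite{Shi89,BB85,Fis16}.

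\subsection{Organization of the paper}

Section \ref{sec:prelim} collects the facts we need on jets, rational curves and quantum cohomology.

Section \ref{sec:dimension} estimates the dimension of families of rational curves with a contact condition, and encodes this condition in a modification of $X\times\PP^1$.

Section \ref{sec:pade} constructs the Pad\'e approximants and proves that they are nonzero.

Section \ref{sec:main} starts with the extremal examples. It then proves the Wronskian estimate and deduces the three theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Anticanonical ideals and rational curves}

\begin{convention}
We work over $\CC$. Throughout, $X$ is a smooth rationally connected projective variety of dimension $n\geq1$ with $-K_X$ nef, and $B$ is a fixed very ample divisor on $X$. We write $c_1=c_1(X)$, $r=r(X)$, and $d(\beta)=-K_X\cdot\beta$ for $\beta\in H_2(X,\ZZ)$.

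Let $H^j\subseteq H^{2j}(X,\CC)$ be the span of the algebraic classes, and put
$$
H=\bigoplus_jH^j,\qquad H^{\geq k}=\bigoplus_{j\geq k}H^j.
$$
For a closed subset $\Sigma\subseteq X$, let $H_\Sigma\subseteq H$ be the span of the classes of subvarieties of $\Sigma$. It is stable under multiplication by $c_1$, and it lies in $H^{\geq k}$ if $\codim\Sigma\geq k$. We keep this notation after extending scalars.

Let $t$ be the affine coordinate on $\PP^1$. For a morphism $f:\PP^1\to X$ and an ideal sheaf $\fa$ on $X$, we denote by $\ord_f(\fa)$ the order of vanishing of $f^{-1}\fa$ at $t=0$. The zero locus of $\fa$ is denoted by $Z(\fa)$.
\end{convention}

\begin{definition}[Anticanonical ideals]
A nonzero ideal sheaf $\fa$ is \emph{anticanonical of level $N$}, where $N$ is a positive integer, if $\fa\otimes M$ is globally generated for some line bundle $M\equiv-NK_X$.
\end{definition}

These are exactly the base ideals in Theorem \ref{thm:intro2}. For example, if $D\equiv-K_X$ is effective and $ND$ is integral, then $\mathcal{O}_X(-ND)$ is anticanonical of level $N$. Levels add under products.

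\begin{theorem}[Thresholds and jets, {\cite[Corollary 0.2]{Mus02}}]\label{thm:mustata}
Let $\fb$ be a nonzero proper ideal sheaf on $X$. Let $J$ be the smooth variety of jets $\operatorname{Spec}\CC[t]/(t^\ell)\to X$. If $\ell$ is sufficiently divisible, then the closed subset of $J$ consisting of the jets on which $\fb$ vanishes has codimension $\ell\cdot\lct(X,\fb)$.
\end{theorem}

A nonconstant morphism $f:\PP^1\to X$ is \emph{free} if $f^*T_X$ is globally generated. Its anticanonical degree is then at least $2$.

\begin{theorem}[Rational curves]\label{thm:curves}
The following statements hold.
\begin{enumerate}
\item For every jet $\operatorname{Spec}\CC[t]/(t^\ell)\to X$ and every $y\in X$, there is a morphism $f:\PP^1\to X$ which has this jet at $0$ and satisfies $f(\infty)=y$.
\item For every $b$, there is a proper closed subset $\Delta_b\subset X$ containing the image of every nonconstant nonfree morphism $\PP^1\to X$ of $B$-degree at most $b$.
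\item If $X$ is Fano, then every point of $X$ lies on a rational curve of anticanonical degree at most $n+1$.
\end{enumerate}
\end{theorem}

Statement (1) is weak approximation at places of good reduction \cite{HT06}, applied to $X\times\PP^1\to\PP^1$. For (2) and for Mori's theorem (3), see \cite[\S II.3 and \S V.1]{Kol96}.

\subsection{The quantum differential equation}

Put $\KK=\CC((T))$ and $H_\KK=H\otimes\KK$. For a curve class $\beta$, set
$$
Q^\beta=T^{B\cdot\beta}x^{d(\beta)}.
$$
There are finitely many effective classes of each $B$-degree, and they satisfy $d(\beta)\geq0$. Hence any sum $\sum_\beta a_\beta Q^\beta$ over effective classes, with $a_\beta\in\CC$, lies in $\CC[[T,x]]\subset\KK[[x]]$.

\begin{definition}[The fundamental solution]
Let $\psi$ be the cotangent line class at the first marking of $\overline{M}_{0,2}(X,\beta)$. For $\gamma\in H$, put
$$
L(z)\gamma=\gamma+\sum_{\beta\neq0}Q^\beta\,\ev_{2*}\left(\frac{\ev_1^*\gamma}{-z-\psi}\cap[\overline{M}_{0,2}(X,\beta)]^{\vir}\right),
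$$
and write $L=L(1)$. Let $\star$ be the small quantum product, and put
$$
\nabla=x\frac{d}{dx}+c_1\star,\qquad \nabla_0=x\frac{d}{dx}+c_1\cup.
$$
\end{definition}

Virtual classes and cotangent line classes are algebraic, so these operators act on $H_\KK[[x]]$.

\begin{proposition}[The quantum differential equation]\label{prop:qde}
The operator $L$ is an automorphism of the $\KK[[x]]$-module $H_\KK[[x]]$, and
$$
\nabla\circ L=L\circ\nabla_0.
$$
The operator $\nabla$ preserves $H_\KK[x]$ and raises the degree in $x$ by at most $n+1$.
\end{proposition}

\begin{proof}
The entries of $L-\mathrm{id}$ lie in $T\CC[[T,x]]$, so $L$ is invertible. The displayed identity is the standard consequence of the topological recursion relation and the divisor equation; see \cite{Giv96} or \cite[\S 2.4]{Iri17}, where $L^{-1}$ is denoted by $M$. By homogeneity, the coefficient of $Q^\beta$ in $c_1\star$ maps $H^j$ to $H^{j+1-d(\beta)}$. It is therefore zero if $d(\beta)>n+1$.
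\end{proof}

\section{Dimension lemmas for contact conditions}\label{sec:dimension}

The two subsections below give the geometric estimates needed in Section \ref{sec:pade}. We use the following data in both sections.

\begin{setup}\label{setup}
Fix:
\begin{enumerate}
\item a proper anticanonical ideal $\fb$ of level $N$, with threshold $\lambda=\lct(X,\fb)$;
\item anticanonical ideals $\fa_0,\dots,\fa_p$ of levels $N_0,\dots,N_p$, where $\fa_0=\fb$ and $N_0=N$;
\item a log resolution $\pi:Y\to X$ of $\fb$, with
$$
\fb\cdot\mathcal{O}_Y=\mathcal{O}_Y\Big(-\sum_im_iE_i\Big),\qquad K_Y=\pi^*K_X+\sum_i(a_i-1)E_i,
$$
where $\sum E_i$ has simple normal crossings and contains the exceptional locus;
\item a positive integer $\ell$ for which Theorem \ref{thm:mustata} holds.
\end{enumerate}
We have $a_i\geq1$ and $a_i\geq\lambda m_i$ for all $i$. We call $E_i$ an \emph{lc place} if $a_i=\lambda m_i$.
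\end{setup}

\subsection{Curves through a very general point}

Let $y\in X\setminus\pi(\bigcup E_i)$. For $\alpha\in H_2(X,\ZZ)$ and $j\in\ZZ$, let $\Hom_y(\alpha,j)$ be the space of morphisms $f:\PP^1\to X$ of class $\alpha$ with
$$
f(\infty)=y,\qquad \ord_f(\fb)\geq j.
$$
Such a morphism has a unique lift $g:\PP^1\to Y$. Its \emph{contact vector} $\mu=(\mu_i)$ records the orders of the divisors $g^*E_i$ at $0$. Thus $\ord_f(\fb)=\sum m_i\mu_i$.

\begin{lemma}[The dimension estimate]\label{lem:dimension}
Let $y$ be very general. Then, for all $\alpha$ and $j$,
$$
\dim\Hom_y(\alpha,j)\leq d(\alpha)-\lambda j.
$$
If an irreducible component has dimension $d(\alpha)-\lambda j$, then the contact vector of its general member has $\mu_i=0$ unless $E_i$ is an lc place.
\end{lemma}

\begin{proof}
Consider the morphisms $g:\PP^1\to Y$ with $g(\infty)\notin\bigcup E_i$. Decompose their parameter space into countably many smooth irreducible locally closed subvarieties $R$, on each of which the curve class and the contact vector are constant. By generic smoothness, for very general $y$, each evaluation map $R\to X$, $g\mapsto\pi(g(\infty))$, is a submersion along its fibre over $y$.

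Take $g$ in such a fibre, and let $\alpha$ be the class of $\pi\circ g$. Let $e_i$ be local equations for the divisors $E_i$ through $g(0)$. Define $\mathcal{E}\subseteq g^*T_Y$ to be the subsheaf of sections $v$ such that each $de_i(v)$ vanishes to order at least $\mu_i$ at $0$. The $de_i$ are linearly independent at $g(0)$, so $\mathcal{E}$ has colength $\sum\mu_i$. Since $\deg g^*E_i\geq\mu_i$ and $a_i\geq1$,
$$
\deg\mathcal{E}=d(\alpha)-\sum_i(a_i-1)\deg g^*E_i-\sum_i\mu_i\leq d(\alpha)-\sum_ia_i\mu_i.
$$

The tangent space $T_gR$ is contained in $H^0(\PP^1,\mathcal{E})$, and it surjects onto the fibre of $\mathcal{E}$ at $\infty$. Hence $\mathcal{E}$ is a sum of line bundles of nonnegative degree, and $h^0(\mathcal{E})=\deg\mathcal{E}+n$. The fibre of $R$ over $y$ therefore has dimension at most $d(\alpha)-\sum a_i\mu_i$.

The space $\Hom_y(\alpha,j)$ is a countable union of images of such fibres, and for each of them
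$$
\sum_ia_i\mu_i\geq\lambda\sum_im_i\mu_i\geq\lambda j.
$$
This proves the bound. In a component attaining the bound, one of these images is dense. For this image both inequalities are equalities, which gives the last assertion.
\end{proof}

\begin{definition}[Maximal families]
For very general $y$, a \emph{maximal family} of class $\beta$ is an irreducible component of $\Hom_y(\beta,\ell)$ of dimension $d(\beta)-\lambda\ell$.
\end{definition}

\begin{lemma}[Existence of maximal families]\label{lem:existence}
For very general $y$, there is a maximal family.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:mustata}, there is an irreducible subvariety $\Xi\subset J$ of codimension $\lambda\ell$ consisting of jets on which $\fb$ vanishes. By Theorem \ref{thm:curves}(1), there is a morphism $f$ with $f(\infty)=y$ whose jet at $0$ lies in $\Xi$. Let $\beta$ be its class.

The space of morphisms sending $\infty$ to $y$ has dimension at least $\chi(f^*T_X(-1))=d(\beta)$ at $f$. As $J$ is smooth, the inverse image of $\Xi$ in this space has dimension at least $d(\beta)-\lambda\ell$ at $f$. It is contained in $\Hom_y(\beta,\ell)$, and Lemma \ref{lem:dimension} completes the proof.
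\end{proof}

\subsection{A modification of the trivial family}

\begin{construction}[The family $\cX$]\label{con:family}
Let $\CC^*$ act on $X\times\PP^1$ through the second factor, with weight $z$ on $T_0\PP^1$. The ideals $\fa_i+(t^\ell)$ are invariant and cosupported in $X\times\{0\}$. Functorial principalization of their product \cite[Chapter 3]{Kol07} gives an equivariant morphism
$$
\rho:\cX\longrightarrow X\times\PP^1
$$
which is a composite of blow-ups along smooth centers over $0\in\PP^1$. Each factor of the product becomes invertible, and we write
$$
(\fa_i+(t^\ell))\cdot\mathcal{O}_{\cX}=\mathcal{O}_{\cX}(-F_i).
$$
Fix an ample divisor $\mathcal{B}$ on $\cX$ whose restriction to the fibre over $\infty$ is linearly equivalent to a multiple of $B$.

We identify this fibre with $X$, and so regard $H_2(X,\ZZ)$ as a direct summand of $H_2(\cX,\ZZ)$. A class $\sigma\in H_2(\cX,\ZZ)$ is \emph{normalized} if it has degree one over $\PP^1$ and zero image in $H_2(X,\ZZ)$. Every class of degree one over $\PP^1$ is uniquely of the form $\sigma+\beta$, with $\sigma$ normalized and $\beta\in H_2(X,\ZZ)$.

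For $f:\PP^1\to X$, let $\widetilde f$ be the section of $\cX$ lifting the graph of $f$. Then
\begin{equation}\label{eq:contact}
F_i\cdot\widetilde f=\min\{\ell,\ord_f(\fa_i)\}.
\end{equation}
A genus-zero stable map of class $\sigma+\beta$ consists of one section $\widetilde f$ and of trees mapping to fibres. We call $f$ its \emph{horizontal map}.
\end{construction}

\begin{lemma}[The contact inequality]\label{lem:contact}
Consider a genus-zero stable map to $\cX$ of class $\sigma+\beta$, with horizontal map $f$. Let $\gamma_0\in H_2(X,\ZZ)$ be the image of the class of its vertical part over $0$. Then
$$
F_i\cdot\sigma\leq\ord_f(\fa_i)+N_i\,d(\gamma_0).
$$
If $f(\infty)\notin Z(\fa_i)$, then $F_i\cdot\sigma\leq N_i\,d(\beta)$.
\end{lemma}

\begin{proof}
Choose $M\equiv-N_iK_X$ with $\fa_i\otimes M$ globally generated, and use the same letter for its pullback to $\cX$. Let $C$ be an irreducible curve in the fibre over $0$. At the generic point of $C$, the line bundle $\mathcal{O}(-F_i)$ is generated either by $t^\ell$ or, after trivializing $M$, by a global section of $\fa_i\otimes M$. In the first case $F_i\cdot C\leq0\leq M\cdot C$. In the second case $(M-F_i)\cdot C\geq0$. So $F_i\cdot C\leq M\cdot C$ in both cases.

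The divisor $F_i$ is disjoint from the other fibres. Summing over the components of the stable map and using \eqref{eq:contact} gives the first inequality.

If $f(\infty)\notin Z(\fa_i)$, some section of $\fa_i\otimes M$ has nonzero pullback under $f$. Hence $\ord_f(\fa_i)\leq\deg f^*M$. The second inequality follows because $M$ is nef.
\end{proof}

\begin{lemma}[Sections through a very general point]\label{lem:sections}
For very general $y\in X$, every section of $\cX\to\PP^1$ through $(y,\infty)$ has globally generated normal bundle. The space of sections of class $\sigma+\beta$ through $(y,\infty)$ is therefore unobstructed, of dimension $d(\beta)-K_{\cX/X\times\PP^1}\cdot\sigma$.
\end{lemma}

\begin{proof}
Apply generic smoothness to evaluation at $\infty$ on the spaces of sections, as in Lemma \ref{lem:dimension}. The normal bundle $\mathcal{N}$ of a section through $(y,\infty)$ is then generated by global sections at $\infty$, hence everywhere. Thus $H^1(\mathcal{N}(-1))=0$, and
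$$
h^0(\mathcal{N}(-1))=\deg\mathcal{N}=d(\beta)-K_{\cX/X\times\PP^1}\cdot\sigma.\qedhere
$$
\end{proof}

\section{Pad\'e approximants from anticanonical ideals}\label{sec:pade}

We attach a series $V\in H_\KK[[x]]$ to each normalized class $\sigma$ and show that $LV$ is a polynomial. We then choose $\sigma$ so that $V$ is nonzero. The outcome is summarized in Proposition \ref{prop:pade}.

\subsection{Polynomiality}

\begin{definition}[The series of a normalized class]\label{def:V}
Fix a normalized class $\sigma$. Let $\mathcal{M}_\beta$ be the fibre over $\infty$ of the evaluation morphism
$$
\overline{M}_{0,1}(\cX,\sigma+\beta)\longrightarrow\cX\longrightarrow\PP^1.
$$
Give it the equivariant virtual class obtained by Gysin pullback. It is proper, it has an evaluation map $\ev:\mathcal{M}_\beta\to X$, and it is empty unless $\beta$ is effective or zero. Let $\mathcal{U}_\beta\subseteq\mathcal{M}_\beta$ be the open substack of maps with no vertical component over $\infty$. Forgetting the marking identifies $\mathcal{U}_\beta$, with its virtual class, with an open substack of $\overline{M}_{0,0}(\cX,\sigma+\beta)$.

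A $\CC^*$-fixed stable map has constant horizontal map and has vertical components only over $0$ and $\infty$. The class of its part over $\infty$ is locally constant on the fixed locus. Hence the fixed locus $\mathcal{U}_\beta^{\CC^*}$ is open and closed in $\mathcal{M}_\beta^{\CC^*}$, and in particular proper. Put
$$
V_\beta(z)=\ev_*\left(\frac{[\mathcal{U}_\beta^{\CC^*}]^{\vir}}{e(N^{\vir})}\right)\in H[z,z^{-1}],
\qquad
V=\sum_\beta Q^\beta V_\beta(1)=\sum_{d\geq0}V_d\,x^d,
$$
where $N^{\vir}$ is the virtual normal bundle and $V_d\in H_\KK$.
\end{definition}

\begin{proposition}[Polynomiality]\label{prop:polynomial}
Put $m=K_{\cX/X\times\PP^1}\cdot\sigma$. Then $LV$ is a polynomial in $x$ of degree at most $m$.
\end{proposition}

\begin{proof}
The virtual dimension of $\mathcal{M}_\beta$ is $n+d(\beta)-m$. By properness, $\ev_*[\mathcal{M}_\beta]^{\vir}$ is an element of $H[z]$, homogeneous of degree $m-d(\beta)$. It vanishes when $d(\beta)>m$.

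We compute this class by virtual localization \cite{GP99}, as for graph spaces \cite{Giv96,Iri17}. The fixed locus of $\mathcal{M}_\beta$ is the disjoint union of $\mathcal{U}_\beta^{\CC^*}$ and the stacks
$$
\mathcal{U}_{\beta'}^{\CC^*}\times_X\overline{M}_{0,2}(X,\beta''),\qquad \beta'+\beta''=\beta,\quad\beta''\neq0.
$$
The second factor parametrizes the tree over $\infty$, and its first marking is the node joining it to the section. Since $\cX$ is a product near $\infty$, the normalization sequence at this node identifies the fixed virtual class with the Gysin pullback of the product of the two virtual classes along the diagonal of $X$.

In $\overline{M}_{0,1}(\cX,\sigma+\beta)$, the tree adds two moving directions. One displaces it from the fibre over $\infty$ and has Euler class $-z$. The other smooths the node and has Euler class $-z-\psi$. The Gysin pullback defining $\mathcal{M}_\beta$ cancels the first factor. Consequently,
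$$
\sum_\beta Q^\beta\ev_*[\mathcal{M}_\beta]^{\vir}=L(z)\sum_\beta Q^\beta V_\beta(z).
$$
Setting $z=1$ gives the result.
\end{proof}

\subsection{Nonvanishing}

From now on, $y\in X$ is a very general point. We require that Lemmas \ref{lem:dimension} and \ref{lem:sections} hold at $y$, and that $y$ lies in none of the sets $\Delta_b$ of Theorem \ref{thm:curves}(2).

\begin{construction}[The choice of $\sigma$]\label{con:sigma}
By Lemma \ref{lem:existence}, we can fix an integer $d$ which is the anticanonical degree of a maximal family. Let $b$ be the smallest $B$-degree of a maximal family of anticanonical degree $d$.

On each maximal family, the class of $\widetilde f$ is constant for $f$ in a dense open subset. Among the maximal families with degrees $d$ and $b$, choose one, $W$, for which $\mathcal{B}\cdot\widetilde f$ is smallest for general $f\in W$. Let $\beta_W$ be the class of $W$, and write the class of this general section as $\sigma+\beta_W$ with $\sigma$ normalized.
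\end{construction}

\begin{lemma}[Degrees of $\sigma$]\label{lem:sigma}
We have $F_0\cdot\sigma=\ell$ and $K_{\cX/X\times\PP^1}\cdot\sigma=\lambda\ell$.
\end{lemma}

\begin{proof}
The first equality follows from \eqref{eq:contact}. By the same formula, the space of sections of class $\sigma+\beta_W$ through $(y,\infty)$ maps injectively into $\Hom_y(\beta_W,\ell)$. Its image contains a dense subset of $W$. By Lemma \ref{lem:dimension}, this space has dimension $d-\lambda\ell$. Now compare with Lemma \ref{lem:sections}.
\end{proof}

\begin{proposition}[Nonvanishing]\label{prop:nonzero}
Assume that $N\lambda<1$, and choose $\sigma$ as in Construction \ref{con:sigma}. Then the coefficient of $T^bx^d$ in the $H^0$-component of $V$ is positive.
\end{proposition}

\begin{proof}
Let $\beta$ be a class with $B\cdot\beta=b$ and $d(\beta)=d$. We show that the $H^0$-component of $V_\beta(1)$ is nonnegative, and that it is positive for $\beta=\beta_W$.

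\emph{Step 1: reduction to a cycle in an affine space.} Let $\mathcal{U}\subseteq\mathcal{U}_\beta$ be the fibre of $\ev$ over $y$, with the virtual class obtained by Gysin pullback. By Lemma \ref{lem:sigma}, its virtual dimension is
$$
v=d-\lambda\ell.
$$
The $H^0$-component of $V_\beta(z)$ is the integral of $1$ over $[\mathcal{U}]^{\vir}$, defined by localization.

Embed $X$ in $\PP^w$ by $|B|$, so that $y=[1:0:\dots:0]$. Givental's morphism from the graph space of $\PP^w$ to the space of tuples of polynomials \cite{Giv96} induces an equivariant morphism
$$
\overline{M}_{0,0}(\cX,\sigma+\beta)\longrightarrow\PP\big(\CC[t]_{\leq b}^{\oplus(w+1)}\big).
$$
It sends a stable map to the tuple of coprime polynomials defining its horizontal map, multiplied by $\prod_{u\neq\infty}(t-u)^{B\cdot\gamma_u}$. Here $\gamma_u$ is the class in $X$ of the vertical part over $u$.

Let $\mathbb{A}$ be the affine space of tuples $(P_0,\dots,P_w)$ in which $P_0$ is monic of degree $b$ and the other entries have degree less than $b$. As a set, the inverse image of $\mathbb{A}$ is $\mathcal{U}$. We obtain a proper equivariant morphism
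$$
\phi:\mathcal{U}_{\mathrm{red}}\longrightarrow\mathbb{A}.
$$
The coefficients of $t^i$ span a weight space of $\mathbb{A}$ of weight $(b-i)z$. All these weights are positive. Hence the localized integral of $1$ over an invariant subvariety of $\mathbb{A}$ of dimension $v$ is a positive multiple of $z^{-v}$. Indeed, a Gr\"obner degeneration reduces this to the case of a coordinate subspace.

It is therefore enough to prove that $\phi_*[\mathcal{U}]^{\vir}$ is a sum of fundamental classes of invariant subvarieties of dimension $v$, and that this sum is nonempty for $\beta=\beta_W$.

\emph{Step 2: the dimension of the image.} Consider a stable map in $\mathcal{U}$ with horizontal map $f$ of class $\alpha$. Write
$$
\beta=\alpha+\gamma_0+\gamma',\qquad \gamma'=\sum_{u\neq0}\gamma_u.
$$
By Lemmas \ref{lem:contact} and \ref{lem:sigma},
$$
f\in\Hom_y\big(\alpha,\ \ell-Nd(\gamma_0)\big).
$$

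Call a tree over $u\neq0$ \emph{mobile} if $f(u)\notin\Delta_b$, and let $q$ be the number of mobile trees. A mobile tree has a noncontracted component whose image contains $f(u)$, and this component is free. As $-K_X$ is nef, it follows that
$$
d(\gamma')\geq2q.
$$
The remaining trees lie over the set $f^{-1}(\Delta_b)$, which is finite because $f(\infty)=y\notin\Delta_b$.

Fix $\alpha$, $\gamma_0$, the classes of the trees away from $0$, and which of these trees are mobile. There are finitely many choices. The image under $\phi$ is then determined by $f$ and the positions of the trees. By Lemma \ref{lem:dimension}, the corresponding part of $\phi(\mathcal{U})$ has dimension at most
\begin{equation}\label{eq:defect}
d(\alpha)-\lambda\big(\ell-Nd(\gamma_0)\big)+q
=v-(1-N\lambda)\,d(\gamma_0)-\big(d(\gamma')-q\big).
\end{equation}
Both subtracted terms are nonnegative, so $\dim\phi(\mathcal{U})\leq v$.

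\emph{Step 3: the components of dimension $v$.} Suppose that one of these parts has dimension $v$. Since $N\lambda<1$ and $d(\gamma')\geq2q$, formula \eqref{eq:defect} gives
$$
d(\gamma_0)=d(\gamma')=q=0.
$$
Thus $d(\alpha)=d$, and along each $v$-dimensional component $f$ runs through a dense subset of a maximal family $W'$ of class $\alpha$. By the minimality of $b$, we have $B\cdot\alpha=b$. Hence $\gamma_0=\gamma'=0$ and $\alpha=\beta$. So every $v$-dimensional component of $\phi(\mathcal{U})$ is the closure in $\mathbb{A}$ of a maximal family $W'$ of class $\beta$.

Take a stable map lying over a general point $f$ of such a component. Its horizontal map is $f$. By the choice of $W$ and of $\mathcal{B}$,
$$
\mathcal{B}\cdot\widetilde f\geq\mathcal{B}\cdot(\sigma+\beta_W)=\mathcal{B}\cdot(\sigma+\beta).
$$
Since $\mathcal{B}$ is ample, the stable map has no vertical components, and it equals $\widetilde f$. It has no nontrivial automorphisms. By Lemma \ref{lem:sections}, $\mathcal{U}$ is smooth and unobstructed at this point. Therefore the component occurs in $\phi_*[\mathcal{U}]^{\vir}$ with coefficient one.

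As $\dim\phi(\mathcal{U})\leq v$, the equivariant Chow group of $\phi(\mathcal{U})$ in dimension $v$ is freely generated by its $v$-dimensional components. So $\phi_*[\mathcal{U}]^{\vir}$ is the sum of their fundamental classes. For $\beta=\beta_W$, the closure of $W$ is one of them.
\end{proof}

\subsection{The approximants}

\begin{proposition}[Pad\'e approximants]\label{prop:pade}
In Set-up \ref{setup}, assume that $N\lambda<1$. Then there are a morphism $f:\PP^1\to X$ and a series $V=\sum_dV_dx^d\in H_\KK[[x]]$ with the following properties.
\begin{enumerate}
\item We have $\ord_f(\fb)\geq\ell$, and the contact vector of $f$ has $\mu_i=0$ unless $E_i$ is an lc place.
\item The series $LV$ is a polynomial in $x$ of degree at most $\lambda\ell$.
\item The $H^0$-component of $V$ is nonzero.
\item If $N_i\,d<\min\{\ell,\ord_f(\fa_i)\}$, then $V_d\in H_{Z(\fa_i)}$.
\end{enumerate}
\end{proposition}

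\begin{proof}
Choose $W$ and $\sigma$ as in Construction \ref{con:sigma}. Let $f$ be a general member of $W$, and let $V$ be the series of $\sigma$. Then (1) follows from Lemma \ref{lem:dimension}, and (2) from Proposition \ref{prop:polynomial} and Lemma \ref{lem:sigma}. Statement (3) is Proposition \ref{prop:nonzero}.

By \eqref{eq:contact}, the minimum in (4) is $F_i\cdot\sigma$. If $N_i\,d(\beta)<F_i\cdot\sigma$, then Lemma \ref{lem:contact} gives $\ev(\mathcal{U}_\beta)\subseteq Z(\fa_i)$. The class $V_\beta(1)$ is then pushed forward from the Chow group of $Z(\fa_i)$, which proves (4).
\end{proof}

\section{Lower bounds for log canonical thresholds}\label{sec:main}

Before proving the theorems, we show that the constant and the nefness hypothesis in Theorem \ref{thm:intro1} are both optimal.

\begin{example}[Projective bundles]\label{ex:sharp}
Let $p,q,e\geq1$, and let $P=\PP_{\PP^q}(\mathcal{O}^{\oplus p}\oplus\mathcal{O}(e))$, with the quotient convention. Then $r(P)=(p+1)(q+1)$. Let $F$ be the pullback of a hyperplane, and let $E=\PP(\mathcal{O}^{\oplus p})$. The nef cone of $P$ is spanned by $F$ and $E+eF$. The divisor
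$$
D=(p+1)E+(pe+q+1)F\sim(p+1)(E+eF)+(q+1-e)F
$$
is anticanonical, and
$$
\lct(P,D)=\frac{1}{pe+q+1}.
$$

If $e=q+1$, then $-K_P$ is nef and big, and $\lct(P,D)=1/r(P)$. If $e>q+1$, then $-K_P$ is not nef, and $\lct(P,D)<1/r(P)$. If $e=q$ and $p=1$, then $P$ is a Fano manifold of dimension $n=q+1$, with $r(P)=2n$ and $\alpha(P)\leq1/(2n-1)$.
\end{example}

\subsection{The Wronskian estimate}

\begin{lemma}[Orders of vanishing]\label{lem:wronskian}
Let $V=\sum_dV_dx^d\in H_\KK[[x]]$ be a nonzero series such that $LV$ is a polynomial of degree at most $m$. Let $S\subseteq H_\KK$ be the span of the vectors $c_1^jV_d$ for $j,d\geq0$, and put $\nu=\dim_\KK S$.

Let $\varphi_1,\dots,\varphi_s$ be linear forms on $H_\KK$ whose restrictions to $S$ are linearly independent. Let $e_1,\dots,e_s\geq0$ be real numbers such that
$$
\varphi_i(c_1^jV_d)=0\qquad\text{for all }j\geq0\text{ and }d<e_i.
$$
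Then
$$
e_1+\dots+e_s\leq\nu m+C,\qquad\text{where } C=(n+1)\binom{r}{2}.
$$
\end{lemma}

\begin{proof}
Let $\Lambda\subseteq S[[x]]$ be the $\KK[[x]]$-submodule generated by the series $\nabla_0^jV$ for $j\geq0$. On $x^dS$, the operator $\nabla_0$ acts as $d+c_1$, whose only eigenvalue is $d$. Fix $j$ and $d$, and let $d'>d$. By the Chinese remainder theorem, some polynomial in $\nabla_0$ acts as $c_1^j$ on $x^dS$ and as zero on $x^iS$ for all $i<d'$ with $i\neq d$. Therefore
$$
x^dc_1^jV_d\in\Lambda+x^{d'}S[[x]]\qquad\text{for every }d'>d.
$$
Krull's intersection theorem gives $x^dc_1^jV_d\in\Lambda$. Hence the series $\nabla_0^jV$ span $S((x))$ over $\KK((x))$.

If one of these series is a $\KK((x))$-linear combination of the preceding ones, then so are all later ones. Thus the first $\nu$ of them form a basis, and
$$
\omega=V\wedge\nabla_0V\wedge\dots\wedge\nabla_0^{\nu-1}V\neq0.
$$
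Extend the restrictions of the $\varphi_i$ to a basis of the dual of $S$, and write $\omega$ as a determinant in these coordinates. For $i\leq s$, every entry of the $i$-th row vanishes to order at least $e_i$ at $x=0$. So $\omega$ vanishes to order at least $\sum e_i$.

Put $\xi=LV$. By Proposition \ref{prop:qde},
$$
\Big({\textstyle\bigwedge^\nu}L\Big)\,\omega=\xi\wedge\nabla\xi\wedge\dots\wedge\nabla^{\nu-1}\xi.
$$
The left side is nonzero and has the same order of vanishing as $\omega$. The right side is a polynomial in $x$ of degree at most $\nu m+(n+1)\binom{\nu}{2}$. Since $\nu\leq r$, the inequality follows.
\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{thm:codim}
Let $\fb$ be an anticanonical ideal of level $N$ with $\codim Z(\fb)\geq k$, where $1\leq k\leq n$. Then
$$
N\cdot\lct(X,\fb)\geq\frac{k}{k+h_k+\dots+h_n}.
$$
In particular, $\lct(X,D)\geq1/r$ for every effective $\QQ$-divisor $D\equiv-K_X$.
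\end{theorem}

\begin{proof}
Put $\lambda=\lct(X,\fb)$ and $h=h_k+\dots+h_n$. We may assume that $\fb$ is proper and that $N\lambda<1$.

First we check that $c_1^{k-1}\neq0$. Take $k-1$ general members of a linear system with base ideal $\fb$. Their intersection contains $Z(\fb)$, so it is nonempty. It has pure codimension $k-1$ because $\codim Z(\fb)\geq k$. Its class $(Nc_1)^{k-1}$ is therefore nonzero.

Apply Proposition \ref{prop:pade} for a sufficiently divisible $\ell$, and let $S$ be as in Lemma \ref{lem:wronskian}. By property (3), $S$ contains a vector $v$ with nonzero $H^0$-component. The vectors $v,c_1v,\dots,c_1^{k-1}v$ are linearly independent modulo $H^{\geq k}$. Thus the image of $S$ in $H_\KK/H^{\geq k}$ has some dimension $s\geq k$, and $\nu\leq s+h$.

Choose $s$ linear forms which vanish on $H^{\geq k}$ and are independent on $S$. By properties (1) and (4), we have $V_d\in H^{\geq k}$ for $d<\ell/N$. Lemma \ref{lem:wronskian} now gives
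$$
\frac{s\ell}{N}\leq(s+h)\lambda\ell+C.
$$
It follows that
$$
N\lambda\geq\frac{s}{s+h}-\frac{CN}{\ell}\geq\frac{k}{k+h}-\frac{CN}{\ell}.
$$
Letting $\ell\to\infty$ proves the first assertion. For the second, take $k=1$ and $\fb=\mathcal{O}_X(-ND)$, and note that $1+h_1+\dots+h_n=r$.
\end{proof}

\begin{theorem}\label{thm:equality}
Let $X$ be a Fano manifold. Then $\alpha(X)=1/r$ if and only if $X\simeq\PP^n$.
\end{theorem}

\begin{proof}
On $\PP^n$, a hyperplane with coefficient $n+1$ attains the bound of Theorem \ref{thm:codim}.

Conversely, suppose that $\alpha(X)=1/r$. By \cite[Theorem 1.7]{Bir21}, an alpha invariant which is at most one is attained by an effective $\QQ$-divisor $D\sim_\QQ-K_X$. Choose $N$ with $ND$ integral, and put $\fb=\mathcal{O}_X(-ND)$, so that $N\lambda=1/r<1$. Let $\Sigma\subset X$ be the union of the images of the lc places in Set-up \ref{setup}, and let $\fa_1$ be its ideal. Since $-K_X$ is ample, $\fa_1$ is anticanonical of some level $N_1$.

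We claim that $H_\Sigma=H^{\geq1}$. Apply Proposition \ref{prop:pade} with $\ell$ large and divisible. Let $\varphi_1$ be the projection to $H^0$. Lemma \ref{lem:wronskian}, applied to $\varphi_1$ alone, gives
$$
\frac{\ell}{N}\leq\frac{\nu\ell}{rN}+C.
$$
For large $\ell$ this forces $\nu=r$, that is, $S=H_\KK$.

Put $m_*=\max_im_i$. By property (1), the contact vector of $f$ is supported on the lc places, and $\fa_1$ vanishes along each of them. Hence
$$
\ord_f(\fa_1)\geq\sum_i\mu_i\geq\frac{\ell}{m_*}.
$$
By property (4), $V_d\in H_\Sigma$ for $d<\ell/(m_*N_1)$. If $H_\Sigma\neq H^{\geq1}$, there is a linear form $\varphi_2$ which vanishes on $H_\Sigma$ and is independent of $\varphi_1$. Then Lemma \ref{lem:wronskian} gives
$$
\frac{\ell}{N}+\frac{\ell}{m_*N_1}\leq r\lambda\ell+C=\frac{\ell}{N}+C,
$$
which is false for large $\ell$. This proves the claim.

In particular, the divisorial components of $\Sigma$ span $H^1$. Each of them has coefficient $r$ in $D$, since it is a log canonical center of $(X,D/r)$. By Theorem \ref{thm:curves}(3), there is a rational curve $\Gamma$, not contained in the support of $D$, with $-K_X\cdot\Gamma\leq n+1$. It must meet some divisorial component $E$ of $\Sigma$. Therefore
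$$
n+1\geq D\cdot\Gamma\geq r\geq n+1.
$$
So $r=n+1$, and $X$ has Picard number one. As $D\geq(n+1)E$, the Fano index of $X$ is at least $n+1$. By the theorem of Kobayashi and Ochiai \cite{KO73}, $X\simeq\PP^n$.
\end{proof}

\begin{theorem}\label{thm:minima}
Let $X$ be a Fano manifold and let $E$ be a prime divisor over $X$. Then
$$
\tau_1(E)+\dots+\tau_n(E)\leq r\,A_X(E).
$$
\end{theorem}

\begin{proof}
Let $\fa_1,\dots,\fa_n$ be anticanonical ideals with $\codim Z(\fa_k)\geq k$. After replacing them by powers, we may assume that they have a common level $N'$. Their product $\fb$ is anticanonical of level $N=nN'$, and we may assume that it is proper. Put $\lambda=\lct(X,\fb)$. Since
$$
A_X(E)\geq\lambda\ord_E(\fb)=N'\lambda\sum_{k=1}^n\frac{\ord_E(\fa_k)}{N'},
$$
it suffices to prove that $N'\lambda\geq1/r$. This is clear if $N\lambda\geq1$, because $r>n$.

Assume that $N\lambda<1$, and apply Proposition \ref{prop:pade}. For $1\leq k\leq n$, choose a linear form $\varphi_k$ which factors through the projection to $H^{k-1}$ and is nonzero on $c_1^{k-1}$. Let $v\in S$ have nonzero $H^0$-component. The matrix with entries $\varphi_k(c_1^{j-1}v)$, for $1\leq j,k\leq n$, is triangular with nonzero diagonal. Hence the $\varphi_k$ are independent on $S$.

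The form $\varphi_k$ vanishes on $H^{\geq k}$, which contains $H_{Z(\fa_k)}$. By property (4), Lemma \ref{lem:wronskian} applies with
$$
e_k=\frac{\min\{\ell,\ord_f(\fa_k)\}}{N'}.
$$
Since $\sum_k\ord_f(\fa_k)=\ord_f(\fb)\geq\ell$, we obtain
$$
\frac{\ell}{N'}\leq\sum_ke_k\leq r\lambda\ell+C.
$$
Letting $\ell\to\infty$ gives $N'\lambda\geq1/r$.
\end{proof}

\begin{corollary}[The anticanonical degree]\label{cor:degree}
Let $X$ be a smooth rationally connected projective variety of dimension $n$ with $-K_X$ nef. Then
$$
(-K_X)^n\leq\big(n\,r(X)\big)^n.
$$
\end{corollary}

\begin{proof}
We may assume that $(-K_X)^n>0$. Let $c$ be a positive rational number with $c^n<(-K_X)^n$, and fix a point of $X$. By asymptotic Riemann--Roch and a count of conditions, there is an effective $\QQ$-divisor $D\sim_\QQ-K_X$ with multiplicity at least $c$ at this point. Blowing up the point shows that $\lct(X,D)\leq n/c$. Theorem \ref{thm:codim} then gives $c\leq n\,r(X)$.
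\end{proof}

\end{document}
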